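\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\var}{\operatorname{var}}

\begin{document}

\title{Limit laws for the bipartite travelling salesman problem with quadratic cost in dimensions two, three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Take $n$ red and $n$ blue independent uniform points in $[0,1]^d$, and let $T_n$ be the least sum of squared edge lengths of a tour that visits every point and alternates colours. We find the limit distribution of $T_n$ for $d=2,3,4$. In dimensions two and three, $T_n-\E T_n$ converges without rescaling to a weighted sum of centred chi-squared variables, so the central limit theorem fails. In dimension four it is asymptotically normal with variance $\pi^{-2}\log n$. Up to a constant and a negligible error, the optimum of this NP-hard problem is an explicit quadratic form in a growing number of cosine coefficients of the two samples. The proof needs no dual formulation of the problem, and it also covers regular spanning subgraphs of any fixed degree, connected or not.

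\noindent\textit{Keywords:} Travelling salesman problem, Random matching, Series expansion, Quadratic form, Limit distribution.

\noindent\textit{JEL Classification:} C14, C61.
\end{abstract}

\section{Introduction}

The study of optimization problems on random points goes back to Beardwood, Halton and Hammersley (1959); see Steele (1997) and Yukich (1998) for surveys. In bipartite problems there are two samples, say sources and destinations, and every edge must join one to the other. A local surplus of one type then has to be offset elsewhere, which creates dependence over long distances. The standard computationally hard example is the bipartite travelling salesman problem, which asks for the cheapest closed tour that alternates between the samples. In this paper we find the limit distribution of its optimal value, for quadratic edge costs, in dimensions two, three and four.

Write $T_n$ for this value when both samples consist of $n$ uniform points in $[0,1]^d$. Its first-order behaviour is understood. Caracciolo et al.\ (2018) solve the problem on the line, and Capelli et al.\ (2018) find that in the plane its mean is asymptotically twice that of the optimal matching. Barthe and Bordenave (2013) and Goldman and Trevisan (2024) prove laws of large numbers at the scale $n^{1-2/d}$, the latter for all $d\geq3$. Much less is known about fluctuations. The Poincar\'e inequality gives $\var(T_n)\leq C\,\E T_n$, which is of order $n^{1/3}$ when $d=3$. To our knowledge, neither a limit distribution nor the order of the variance was known for any $d\geq2$.

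We prove that, with independent standard normal $\xi_k$,
\begin{align}
T_n-\E T_n&\overset{d}{\to}\frac{4}{\pi^2}\sum_{k\in\mathbb N_0^d\setminus\{0\}}\frac{\xi_k^2-1}{|k|^2},&&d=2,3,\label{intro1}\\
\frac{\pi\,(T_n-\E T_n)}{\sqrt{\log n}}&\overset{d}{\to}N(0,1),&&d=4,\label{intro2}
\end{align}
and that the variances converge too. In particular, the variance stays bounded in dimensions two and three, although the mean diverges.

The closest results concern optimal matching. Caracciolo et al.\ (2014) proposed approximating its cost by a negative Sobolev norm, and Ambrosio, Stra and Trevisan (2019) justified this for the mean in the plane. Ledoux (2019) studied the fluctuations of that norm and conjectured corresponding limits for the cost. Feng and Mordant (2026) obtain limit laws on the flat torus for $d=2,3,4$, and Feng (2026) treats $d\geq5$. These proofs rest on the theory of optimal transport, such as duality or the linearization estimates of Goldman, Huesmann and Otto (2021) and Goldman and Huesmann (2022). They do not apply to tours, because an optimal tour need not be an optimal transport plan. The form of our approximating statistic comes from this literature. Our contribution is a proof of the approximation for problems that are not convex.

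We never try to describe the optimal tour. Every vertex has degree two, and this alone determines the derivative of $T_n$ when the points of one colour move along a gradient field, up to a second-order remainder. We expand $T_n$ in a cosine series in all $2n$ points and integrate by parts. The degree constraint then identifies the low-frequency part of the expansion as a weighted sum of squared score statistics. The number of these grows with $n$, as in the series tests of Hong and White (1995), and in dimension four enough of them contribute to give a normal limit.

To control the remainder for $d\geq3$, we show that the longest edge of the optimal tour is $O((\log n/n)^{1/d})$. For matchings, edge lengths are controlled by large-scale regularity theory, see e.g.\ Goldman, Koch and Trevisan (2026). We use instead the invariance of the sample under volume-preserving flows, which forces the edge vectors to be nearly free of rotation on average. This is a version of the statistical tilt symmetry of disordered systems (Schulz et al., 1988).

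Section \ref{sec:setup} describes a class of problems that includes tours. Section \ref{sec:stat} defines the approximating statistic, and Section \ref{sec:asy} gives the assumptions and results. Section \ref{sec:concl} notes what remains open. The proofs are in Appendix A.

\section{Basic setup and examples}\label{sec:setup}

Let $d\geq2$ and $\Omega=[0,1]^d$, with red points $X_1,\ldots,X_n\in\Omega$ and blue points $Y_1,\ldots,Y_n\in\Omega$. A bipartite graph is a set $G$ of pairs $(i,j)$, with $i$ a red index and $j$ a blue index. Given a nonempty family $\mathcal G_n$ of admissible graphs, the optimal cost is
\begin{equation}\label{F}
F=\min_{G\in\mathcal G_n}\sum_{(i,j)\in G}|X_i-Y_j|^2 .
\end{equation}
We suppress its dependence on $n$. In each of the following examples all vertices have the same degree $\kappa$, and $n\geq\kappa$.

\begin{example}[\textit{Alternating Tours}]\label{ex:tour}
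$\mathcal G_n$ consists of the Hamiltonian cycles of the complete bipartite graph, so $\kappa=2$ and $F=T_n$. Computing $T_n$ is NP-hard already in the plane, since it decides whether a grid graph is Hamiltonian (Itai, Papadimitriou and Szwarcfiter, 1982).
\end{example}

\begin{example}[\textit{Factors}]\label{ex:factor}
$\mathcal G_n$ consists of all $\kappa$-regular graphs. For $\kappa=1$ these are the perfect matchings, and we write $M_n$ for the optimal cost.
\end{example}

\begin{example}[\textit{Connected Factors}]\label{ex:conn}
$\mathcal G_n$ consists of all connected $\kappa$-regular graphs, with $\kappa\geq3$. Goldman and Trevisan (2024) give the first-order theory for this network design problem.
\end{example}

Distinct graphs give distinct polynomials in (\ref{F}). Outside a null set of configurations, the optimal graph $G$ is therefore unique and locally constant, and
\begin{equation}\label{grad}
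\nabla_{X_i}F=2\sum_{j:(i,j)\in G}(X_i-Y_j),\qquad
\nabla_{Y_j}F=2\sum_{i:(i,j)\in G}(Y_j-X_i).
\end{equation}
In particular $|\nabla F|^2\leq8\kappa F$. Let $r$ be the length of the longest edge of $G$. Spreading the cost of each edge evenly along it gives a measure of total mass $F$,
\[
\mathcal E=\sum_{(i,j)\in G}|X_i-Y_j|^2\int_0^1\delta_{(1-t)X_i+tY_j}\,dt .
\]

\section{Approximating statistic}\label{sec:stat}

List the points as $Z_1,\ldots,Z_{2n}$, red ones first, and put $s_\alpha=1$ for red points and $s_\alpha=-1$ for blue points. For $k\in\mathbb N_0^d$, let $\phi_k(x)$ be $\prod_{l}\cos(\pi k_lx_l)$ normalized in $L^2(\Omega)$, and let $\lambda_k=\pi^2|k|^2$. The score for a difference between the two samples in the direction $\phi_k$ is
\[
S_k=n^{-1/2}\sum_\alpha s_\alpha\phi_k(Z_\alpha).
\]
For an integer $K\geq1$, put $H_K(x,y)=\sum_{0<|k|\leq K}\phi_k(x)\phi_k(y)/\lambda_k$ and define
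\begin{equation}\label{Q}
Q_K=\sum_{0<|k|\leq K}\frac{S_k^2-n^{-1}\sum_\alpha\phi_k(Z_\alpha)^2}{\lambda_k}
=\frac1n\sum_{\alpha\neq\beta}s_\alpha s_\beta H_K(Z_\alpha,Z_\beta).
\end{equation}
No optimization is needed to compute it.

The link between $F$ and $Q_K$ is a balance relation. If $G$ is $\kappa$-regular, then for every function $u$,
\[
\sum_{(i,j)\in G}\{u(X_i)-u(Y_j)\}=\kappa\sum_\alpha s_\alpha u(Z_\alpha).
\]
For $u\in C^2(\Omega)$, Taylor's formula along each edge and (\ref{grad}) give
\begin{equation}\label{balance}
\Big|\sum_i\nabla u(X_i)\cdot\nabla_{X_i}F-2\kappa\sum_\alpha s_\alpha u(Z_\alpha)\Big|\leq2\int|\nabla^2u|\,d\mathcal E ,
\end{equation}
where $|\cdot|$ is the Frobenius norm for matrices. The same holds for the blue points, with $-s_\alpha$ in place of $s_\alpha$.

\section{Asymptotic theory}\label{sec:asy}

Throughout, $C$ and $c$ are positive constants that do not depend on $n$ or $K$.

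\begin{assumption}\label{a:iid}
The points $Z_1,\ldots,Z_{2n}$ are independent and uniform on $\Omega$.
\end{assumption}

\begin{assumption}\label{a:reg}
For a fixed $\kappa\geq1$, every graph in $\mathcal G_n$ is $\kappa$-regular. The family $\mathcal G_n$ is invariant under permutations of the red indices and under permutations of the blue indices.
\end{assumption}

\begin{assumption}\label{a:mean}
$\E F\leq C\log n$ if $d=2$, and $\E F\leq Cn^{1-2/d}$ if $d\geq3$.
\end{assumption}

Call two edges $(i,j)$ and $(i',j')$ of $G\in\mathcal G_n$ \emph{exchangeable} if they share a vertex, or if replacing them by $(i,j')$ and $(i',j)$ gives another member of $\mathcal G_n$.

\begin{assumption}\label{a:exch}
There is a constant $N_0$ with the following property. For any two edges of any $G\in\mathcal G_n$, either they are exchangeable, or all but at most $N_0$ red vertices lie on an edge that is exchangeable with both.
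\end{assumption}

\noindent Assumption \ref{a:mean} says that the constraints raise the expected cost by at most a constant factor over that of a matching. Assumption \ref{a:exch} provides local moves, and is not needed in the plane.

\begin{lemma}\label{l:examples}
Under Assumption \ref{a:iid}, Examples \ref{ex:tour}--\ref{ex:conn} satisfy Assumptions \ref{a:reg}--\ref{a:exch}.
\end{lemma}

\subsection{Quadratic approximation}

Let $\mathcal B_K$ be the partition of $\Omega$ into $K^d$ cubes of side $1/K$, and let $g_K=\sum_{0<|k|\leq2K}\lambda_k^{-1}$. Our first result holds for every $n$.

\begin{theorem}\label{t:ineq}
Under Assumptions \ref{a:iid} and \ref{a:reg}, for every $K\geq1$,
\begin{equation}\label{ineq}
\var(F-\kappa Q_K)\leq C\Big(\frac1{K^2}+\frac{g_K}{n}\Big)\E F+\frac{CK^d}{n}\,\E\sum_{B\in\mathcal B_K}\mathcal E(B)^2 .
\end{equation}
\end{theorem}

\noindent The last term is small when the cost is spread evenly over $\Omega$. In the plane the trivial bound $\sum_B\mathcal E(B)^2\leq F^2$ suffices. In higher dimensions we use the next theorem, where $\ell_n=(\log n/n)^{1/d}$.

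\begin{theorem}\label{t:edge}
Let $d\geq3$. Under Assumptions \ref{a:iid}, \ref{a:reg} and \ref{a:exch},
\[
\P(r>t)\leq Cn^2\exp(-cnt^d)\qquad\text{for all }t\geq\ell_n .
\]
\end{theorem}

\noindent Now set $K_n=\lceil(n/\log n)^{1/4}\rceil$ if $d=2$, and $K_n=\lceil1/\ell_n\rceil$ if $d\geq3$.

\begin{theorem}\label{t:approx}
Let Assumptions \ref{a:iid}--\ref{a:mean} hold, together with Assumption \ref{a:exch} if $d\geq3$. Then
\[
\var(F-\kappa Q_{K_n})\leq
\begin{cases}
Cn^{-1/2}(\log n)^{3/2},&d=2,\\
Cn^{1-4/d}(\log n)^{2/d},&d\geq3.
\end{cases}
\]
\end{theorem}

\subsection{Limit distributions}

The error in Theorem \ref{t:approx} vanishes for $d=2,3$. For $d=4$ it is $O(\sqrt{\log n})$, while $\var(Q_{K_n})$ has order $\log n$. This leads to our main result.

\begin{theorem}\label{t:main}
Let the conditions of Theorem \ref{t:approx} hold, and let $n\to\infty$.

\noindent(i) If $d=2$ or $3$, then with sums over $k\in\mathbb N_0^d\setminus\{0\}$,
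\[
F-\E F\overset{d}{\to}2\kappa\sum_k\frac{\xi_k^2-1}{\lambda_k},\qquad
\var(F)\to8\kappa^2\sum_k\lambda_k^{-2}.
\]
(ii) If $d=4$, then
\[
\frac{F-\E F}{\sqrt{\log n}}\overset{d}{\to}N\Big(0,\frac{\kappa^2}{4\pi^2}\Big),\qquad
\frac{\var(F)}{\log n}\to\frac{\kappa^2}{4\pi^2}.
\]
\end{theorem}

\noindent The limit in (i) has a positive third cumulant, so it is not normal. The limits depend on the family $\mathcal G_n$ only through $\kappa$. In particular, the connectivity constraint has no effect on them.

\begin{corollary}\label{c:tour}
Under Assumption \ref{a:iid}, (\ref{intro1}) and (\ref{intro2}) hold, with convergence of variances. For $d=2,3,4$, the correlation between $T_n$ and the matching cost $M_n$ of the same points tends to one.
\end{corollary}

\subsection{Local differences between the samples}

The approximation also gives the limit when the two densities differ by order $n^{-1/2}$. This determines the local power of $F$ as a two-sample test statistic.

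\begin{theorem}\label{t:local}
Let $d=2$ or $3$, let the conditions of Theorem \ref{t:approx} hold, and let $\E_0F$ be the mean under Assumption \ref{a:iid}. Let $h$ be bounded with $\int h=0$, and put $h_k=\int h\phi_k$. If the blue points are drawn instead from the density $1+n^{-1/2}h$, then
\[
F-\E_0F\overset{d}{\to}\kappa\sum_{k\neq0}\frac{(\sqrt2\,\xi_k-h_k)^2-2}{\lambda_k}.
\]
\end{theorem}

\section{Conclusion}\label{sec:concl}

In dimensions two to four, the fluctuations of the optimal alternating tour are determined by the imbalance between the two samples. They can be computed from the data without finding the tour. Two cases remain open. For $d\geq5$, Theorem \ref{t:approx} and (\ref{varQ}) give $\var(T_n)\leq Cn^{1-4/d}(\log n)^{2/d}$, but our bound on the remainder is no longer negligible and we obtain no limit law. Our argument also needs quadratic costs, because only then is the gradient of the cost linear in the edge vectors.

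\section*{Appendix A}
\setcounter{equation}{0}\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{lemma}{0}\renewcommand{\thelemma}{A\arabic{lemma}}

\begin{proof}[Proof of Lemma \ref{l:examples}]
Assumption \ref{a:reg} is immediate.

The matching cost $M_n$ satisfies Assumption \ref{a:mean}; see Ambrosio, Stra and Trevisan (2019) for $d=2$ and Goldman and Trevisan (2021) for $d\geq3$. For $\kappa\geq2$ we use a standard construction, as in Capelli et al.\ (2018). Order the red points cyclically along a space-filling curve that is H\"older continuous with exponent $1/d$. By concavity, $\sum_i|X_{i+1}-X_i|^2\leq Cn^{1-2/d}$. Relabel the blue points so that the optimal matching pairs $X_i$ with $Y_i$, and join $Y_i$ to $X_i,\ldots,X_{i+\kappa-1}$. This graph is connected and $\kappa$-regular, and its cost is at most $C(M_n+n^{1-2/d})$. Hence Assumption \ref{a:mean} holds in all three examples.

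We turn to Assumption \ref{a:exch}. In Example \ref{ex:tour}, orient the tour, so that each edge has type red-to-blue or blue-to-red. Edges of opposite types are exchangeable, by reversing the path between their blue ends. Two edges of the same type are both exchangeable with the edge of the other type at any red vertex. So $N_0=0$ will do.

In Example \ref{ex:factor}, the edges $(i,j)$ and $(i',j')$ are exchangeable whenever $i$ and $i'$ have no common neighbour. So $N_0=2\kappa^2$ will do.

In Example \ref{ex:conn}, such an exchange is admissible unless deleting the two edges disconnects $G$. For a vertex set $A$, let its cut be the set of edges with exactly one end in $A$. Counting degrees shows that the numbers of cut edges with red end in $A$ and with blue end in $A$ agree modulo $\kappa$. Since $\kappa\geq3$, no cut consists of a single edge, or of two edges at the same red vertex. The symmetric difference of two cuts is a cut. Hence a given edge $(i,j)$ forms a disconnecting pair with at most one edge at each red vertex $i'\neq i$. Two given edges therefore rule out at most two of the $\kappa$ edges at $i'$, and $N_0=2\kappa^2$ will do again.
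\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ineq}]
Let $\|\cdot\|$ be the norm of $L^2(\Omega^{2n})$, and let $\nabla_\alpha$ and $\Delta_\alpha$ act on $Z_\alpha$. The products $\prod_\alpha\phi_{k_\alpha}(Z_\alpha)$ form an orthonormal basis. They are the Neumann eigenfunctions of $\mathcal A=-\sum_\alpha\Delta_\alpha$, with eigenvalues $\pi^2\sum_\alpha|k_\alpha|^2$. Let $\Pi$ project onto those with $0<\sum_\alpha|k_\alpha|^2\leq2K^2$. Then $\Pi Q_K=Q_K$. Since $F$ is Lipschitz,
\begin{equation}\label{high}
\|F-\E F-\Pi F\|^2\leq(2\pi^2K^2)^{-1}\E|\nabla F|^2\leq CK^{-2}\E F .
\end{equation}

It remains to bound $\Psi=\Pi F-\kappa Q_K$. Put $\Phi=\mathcal A^{-1}\Psi$. This is a finite cosine sum with mean zero. By Assumption \ref{a:reg} it is symmetric in the red points and in the blue points. Parseval's identity gives $\sum_{\alpha,\beta}\E|\nabla_\alpha\nabla_\beta\Phi|^2=\|\Psi\|^2$, so by symmetry
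\begin{equation}\label{hess}
\sum_\beta\E|\nabla_\alpha\nabla_\beta\Phi|^2\leq\|\Psi\|^2/n\qquad\text{for every }\alpha .
\end{equation}
Integration by parts gives
\begin{equation}\label{ibp}
\|\Psi\|^2=\E[(F-\kappa Q_K)\mathcal A\Phi]=\E[\nabla F\cdot\nabla\Phi]-\kappa\,\E[\Phi\,\mathcal AQ_K].
\end{equation}

For $\alpha\neq\beta$, let $c_{\alpha\beta}$ be the mean of $\Phi$ when the argument $Z_\alpha$ is replaced by $Z_\beta$. Only basis functions with $k_\alpha=k_\beta$ and all other frequencies zero contribute to this mean. By the definition of $\Pi$,
\[
c_{\alpha\beta}=\sum_{0<|k|\leq K}\E[\Phi\,\phi_k(Z_\alpha)\phi_k(Z_\beta)] .
\]
The product $\phi_k(Z_\alpha)\phi_k(Z_\beta)$ has eigenvalue $2\lambda_k$. Hence, by (\ref{Q}) and symmetry,
\begin{equation}\label{AQ}
\E[\Phi\,\mathcal AQ_K]=\frac2n\sum_{\alpha\neq\beta}s_\alpha s_\beta c_{\alpha\beta}
=2\sum_{\beta\neq1}s_\beta c_{1\beta}-2\sum_{\beta\neq n+1}s_\beta c_{n+1,\beta}.
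\end{equation}

Consider the red part of $\E[\nabla F\cdot\nabla\Phi]$. Define the random function
\[
u(x)=\Phi(x,Z_2,\ldots,Z_{2n}).
\]
We first show that $\nabla_i\Phi$ is close to $\nabla u(X_i)$ for $i\leq n$. They are equal for $i=1$. For $2\leq i\leq n$, put $f_i(x)=\nabla_i\Phi(x,Z_2,\ldots,Z_{2n})$, so that $\nabla_i\Phi=f_i(X_1)$. When arguments $1$ and $i$ coincide, symmetry gives $\nabla_1\Phi=\nabla_i\Phi$, so $\nabla u(X_i)=f_i(X_i)$. Each component of $f_i$ is a combination of the $\phi_k$ with $|k|\leq2K$. The $\phi_k$ are uniformly bounded, so the Cauchy--Schwarz inequality yields
\[
\sup_{x,x'}|f_i(x)-f_i(x')|^2\leq Cg_K\int_\Omega|\nabla f_i|^2 .
\]
The mean of the last integral is $\E|\nabla_1\nabla_i\Phi|^2$. By (\ref{hess}) and $|\nabla F|^2\leq8\kappa F$,
\begin{equation}\label{err1}
\Big|\E\sum_{i\leq n}\nabla_iF\cdot\{\nabla_i\Phi-\nabla u(X_i)\}\Big|\leq C\Big(\frac{g_K}{n}\E F\Big)^{1/2}\|\Psi\| .
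\end{equation}

Next apply (\ref{balance}) to $u$, configuration by configuration. We have $\E u(Z_1)=\E\Phi=0$, and $\E u(Z_\beta)=c_{1\beta}$ for $\beta\neq1$. Thus
\begin{equation}\label{err2}
\Big|\E\sum_{i\leq n}\nabla_iF\cdot\nabla u(X_i)-2\kappa\sum_{\beta\neq1}s_\beta c_{1\beta}\Big|\leq2\,\E\int|\nabla^2u|\,d\mathcal E .
\end{equation}
The function $u$ has only frequencies $|k|\leq2K$. The Sobolev inequality on each cube, followed by Parseval's identity, gives
\[
\sum_{B\in\mathcal B_K}\sup_B|\nabla^2u|^2\leq CK^d\sum_{m=0}^dK^{-2m}\int_\Omega|\nabla^{m+2}u|^2\leq CK^d\int_\Omega|\nabla^2u|^2 .
\]
By (\ref{hess}) the mean of the last integral is at most $\|\Psi\|^2/n$. So the right side of (\ref{err2}) is at most
\begin{equation}\label{err3}
C\Big(\frac{K^d}{n}\E\sum_B\mathcal E(B)^2\Big)^{1/2}\|\Psi\| .
\end{equation}

The blue part is treated in the same way, with main term $-2\kappa\sum_{\beta\neq n+1}s_\beta c_{n+1,\beta}$. By (\ref{AQ}), the two main terms cancel the last term of (\ref{ibp}) exactly. Hence $\|\Psi\|^2$ is at most twice the sum of the bounds (\ref{err1}) and (\ref{err3}). Divide by $\|\Psi\|$, square, and add (\ref{high}).
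\end{proof}

\medskip
The proof of Theorem \ref{t:edge} needs two auxiliary lemmas. To deal with the boundary, we reflect the configuration across the faces of $\Omega$. Let $\Gamma$ be the group generated by these reflections, and let $\dot\gamma$ be the linear part of $\gamma\in\Gamma$. The cubes $\gamma\Omega$ tile $\R^d$, and
\begin{equation}\label{fold}
|\gamma x-\gamma'y|\geq|x-y|\qquad\text{for }x,y\in\Omega,\ \gamma,\gamma'\in\Gamma .
\end{equation}
With $G$ the optimal graph, define two measures and a vector measure on $\R^d$:
\begin{gather*}
\mu=\frac1n\sum_{\gamma,i}\delta_{\gamma X_i},\qquad
\nu=\frac1n\sum_{\gamma,j}\delta_{\gamma Y_j},\\
J=\frac1{\kappa n}\sum_\gamma\sum_{(i,j)\in G}(\gamma X_i-\gamma Y_j)\,\delta_{\gamma X_i}.
\end{gather*}
A \emph{test function} is smooth and compactly supported. A \emph{test field} is a smooth, compactly supported vector field with zero divergence. Given a centre $x_0\in\Omega$, write $f_R(x)=f((x-x_0)/R)$ for either kind of object. We also write $\mu(f)=\int f\,d\mu$ and $J(v)=\int v\cdot dJ$.

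For $0<a\leq\sqrt d$, let $\mathcal D_a$ be the event that each cube of the grid $a\Z^d$ contains at most $2na^d$ of the points $X_i$. On $\mathcal D_a$, every ball of radius $R\geq a$ has $\mu$-measure at most $CR^d$, where $C$ depends only on $d$.

\begin{lemma}\label{l:flow}
Let Assumptions \ref{a:iid} and \ref{a:reg} hold. For each test field $v$ and each $R_0$ there is $c>0$ such that, for all $x_0\in\Omega$ and $0<b\leq a\leq R\leq R_0$,
\[
\P\big(\mathcal D_a,\ r\leq a,\ |J(v_R)|>bR^d\big)\leq4\exp\big(-cnb^4R^{d-2}/a^2\big).
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $v$ and $R_0$. The field
\[
w(x)=\sum_\gamma\dot\gamma^{-1}v_R(\gamma x)
\]
is smooth and has zero divergence, with $|w|\leq C$ and $|\nabla w|\leq C/R$. It satisfies $w(\gamma x)=\dot\gamma w(x)$, so it is tangent to the faces of $\Omega$. By (\ref{fold}), it vanishes on $\Omega\setminus U$ for a box $U\subset\Omega$ with sides at most $CR$. Its flow $\theta_t$ therefore preserves $U$ and Lebesgue measure. Also
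\begin{equation}\label{Jw}
\sum_{(i,j)\in G}(X_i-Y_j)\cdot w(X_i)=\kappa n\,J(v_R).
\end{equation}

Condition on the blue points, on $I=\{i:X_i\in U\}$, and on the red points outside $U$. On $\mathcal D_a$ we have $|I|\leq N=CnR^d$, so we may assume this bound. The vector $\mathbf x=(X_i)_{i\in I}$ is uniform on $U^I$, and this law is the image of a standard Gaussian law under a $CR$-Lipschitz map. Two sets at distance $D$ have standard Gaussian measures whose product is at most $e^{-D^2/4}$ (Maurey, 1991). Hence, conditionally,
\begin{equation}\label{twoset}
\P(A)\,\P(A')\leq\exp\{-c_1\operatorname{dist}(A,A')^2/R^2\}\qquad\text{for }A,A'\subset U^I .
\end{equation}

Suppose that $r\leq a$ and $J(v_R)<-bR^d$. Move the red points by $\theta_t$ and keep the graph $G$. We have $|\theta_tx-x|\leq Ct$ and $|\theta_tx-x-tw(x)|\leq Ct^2/R$. By (\ref{Jw}) and $a\leq R$, the new cost of $G$ is at most
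\[
F-2\kappa nR^dbt+CNt^2 .
\]
Take $t=c_2b$ with $c_2$ small. The new cost is then at most $F-c_3Nb^2$, and the new edge lengths are at most $2a$.

Let $D=c_4\sqrt N\,b^2/a$ and $\eta=\exp\{-c_1D^2/(2R^2)\}$. Choose a conditional quantile $m$ such that $\P(F>m)\leq\eta\leq\P(F\geq m)$. Let $A$ be the set of $\mathbf x$ for which some admissible graph has cost at most $m-c_3Nb^2$ and no edge longer than $2a$. Moving such an $\mathbf x$ a Euclidean distance at most $D$ raises the cost of that graph by at most
\[
4\kappa a\sqrt N\,D+\kappa D^2<c_3Nb^2 ,
\]
provided $c_4$ is small. Thus $A$ is at distance at least $D$ from $\{F\geq m\}$, and (\ref{twoset}) gives $\P(A)\leq\eta$.

If $r\leq a$ and $J(v_R)<-bR^d$, then either $F>m$ or $\theta_t\mathbf x\in A$. Since $t$ is not random, $\theta_t\mathbf x$ has the same law as $\mathbf x$. So this event has conditional probability at most $2\eta$. Applying the same argument to $-v$ completes the proof.
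\end{proof}

Fix a radial test function $\chi$ with $\int\chi=1$, and define the average edge vector at scale $R$ around $x_0$ by
\[
\bar z(R)=R^{-d}\int\chi_R\,dJ .
\]
Let $\mathcal F$ be a finite set of test functions, $\mathcal V$ a finite set of test fields, and $\varepsilon\in(0,1]$. Given $a$, call the pair $(x_0,R)$ \emph{good} if, for all $f\in\mathcal F$ and $v\in\mathcal V$,
\begin{gather}
\max\Big\{\Big|R^{-d}\mu(f_R)-\int f\Big|,\ \Big|R^{-d}\nu(f_R)-\int f\Big|\Big\}\leq\varepsilon\,(a/R)^{5/4},\label{good1}\\
R^{-d}|J(v_R)|\leq\varepsilon a\,(a/R)^{1/4}.\label{good2}
\end{gather}
The next lemma is deterministic. It says that a long edge forces a drift in the edges around it.

\begin{lemma}\label{l:rigid}
Let Assumptions \ref{a:reg} and \ref{a:exch} hold. For every $M\geq1$ there are $\mathcal F$, $\mathcal V$ and $\varepsilon$, not depending on $n$, with the following property. Suppose that $a/2<r\leq a\leq\sqrt d$ and $na^d\geq1/\varepsilon$, that a longest edge has its red end within $\sqrt d\,a$ of $x_0$, and that $(x_0,a)$ is good. Then $|\bar z(Ma)|\geq a/4$.
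\end{lemma}

\begin{proof}
Choose increasing finite sets $\mathcal F_m$ and $\mathcal V_m$ whose unions contain, for each ball of integer radius about the origin, uniformly dense subsets of the test functions and test fields supported in it. Suppose that for each $m$ the claim fails for $\mathcal F_m$, $\mathcal V_m$ and $\varepsilon=1/m$. Rescale the $m$-th counterexample to get the measure
\[
\rho_m=\frac1{\kappa na^d}\sum_\gamma\sum_{(i,j)\in G}\delta_{\left((\gamma X_i-x_0)/a,\ (\gamma Y_j-x_0)/a\right)}
\]
on $\{(x,y):|x-y|\leq1\}$. By (\ref{good1}), both its marginals converge vaguely to Lebesgue measure. Along a subsequence, $\rho_m$ converges vaguely to some $\rho$, whose marginals are Lebesgue measure because $|x-y|\leq1$. By (\ref{good2}),
\begin{equation}\label{curl}
\int(x-y)\cdot v(x)\,d\rho=0\qquad\text{for every test field }v .
\end{equation}
We may also assume that the rescaled longest edge converges to a pair $(x^*,y^*)$, with $|x^*-y^*|\geq1/2$.

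We claim that $\Sigma=\operatorname{supp}\rho\cup\{(x^*,y^*)\}$ is monotone, that is,
\begin{equation}\label{mono}
(x-x')\cdot(y-y')\geq0\qquad\text{for }(x,y),(x',y')\in\Sigma .
\end{equation}
If two edges of the optimal graph are exchangeable, then
\[
|X_i-Y_j|^2+|X_{i'}-Y_{j'}|^2\leq|X_i-Y_{j'}|^2+|X_{i'}-Y_j|^2 .
\]
By (\ref{fold}), this remains true when we apply $\gamma$ to one edge and $\gamma'$ to the other. Expanding the squares shows that any two atoms of $\rho_m$ coming from exchangeable edges satisfy the inequality in (\ref{mono}).

Now $(x,y)$ and $(x',y')$ are limits of atoms of $\rho_m$. If the underlying edges are exchangeable for infinitely many $m$, then (\ref{mono}) follows. Otherwise we use Assumption \ref{a:exch}. In any unit ball, the images of the $N_0$ exceptional red points have mass at most $CN_0/(na^d)\to0$ under the first marginal of $\rho_m$. So there are atoms whose edges are exchangeable with both given edges, and whose first coordinates tend to $(x+x')/2$. Let $y''$ be a limit point of their second coordinates. Then
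\[
(x-x')\cdot(y-y'')\geq0,\qquad(x-x')\cdot(y''-y')\geq0,
\]
and adding these proves (\ref{mono}).

A monotone set has at most one point above almost every $x$ (Alberti and Ambrosio, 1999). So $\rho$ is carried by the graph of a monotone map $\tau$ that preserves Lebesgue measure and has $|\tau(x)-x|\leq1$. By (\ref{curl}), $\tau$ has zero curl in the sense of distributions. Hence $\tau=\nabla\varphi$, and $\varphi$ is convex because $\tau$ is monotone.

The points $y$ that belong to $\partial\varphi(x)$ for more than one $x$ form a null set, since the convex conjugate of $\varphi$ is not differentiable there. For compact $A$, the set $\tau^{-1}(\partial\varphi(A))$ therefore differs from $A$ by a null set, and so $|\partial\varphi(A)|=|A|$. Thus $\det\nabla^2\varphi=1$ on $\R^d$ in the sense of Alexandrov. By the J\"orgens--Calabi--Pogorelov theorem, every such convex function is a quadratic polynomial; for generalized solutions see Caffarelli and Li (2003) or Figalli (2017, Chapter 4).

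Since $\tau(x)-x$ is bounded, it follows that $\tau(x)=x-z_0$ for a constant $z_0$. Apply (\ref{mono}) to $(x^*,y^*)$ and $(x,x-z_0)$ with $x=(x^*+y^*+z_0)/2$. This gives $-|x^*-y^*-z_0|^2\geq0$, so $|z_0|\geq1/2$. But
\[
\bar z(Ma)/a=M^{-d}\int\chi(x/M)(x-y)\,d\rho_m\to z_0 ,
\]
which contradicts $|\bar z(Ma)|<a/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:edge}]
The function $\chi(x)-2^{-d}\chi(x/2)$ is radial and has integral zero. By Newton's theorem it equals $\Delta\psi$ for a test function $\psi$. For each coordinate vector $e$, write
\[
e\,\Delta\psi=\nabla f^e+v^e,\qquad f^e=e\cdot\nabla\psi .
\]
Then $v^e$ is a test field. We always include the $f^e$ in $\mathcal F$ and the $v^e$ in $\mathcal V$.

Suppose that $\mathcal D_a$ holds, $r\leq a\leq R$, and $(x_0,R)$ is good. We have
\[
e\cdot\{\bar z(R)-\bar z(2R)\}=R^{1-d}J\big(\nabla(f^e_R)\big)+R^{-d}J(v^e_R).
\]
As in (\ref{balance}), regularity of $G$ and Taylor's formula give
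\[
\big|J\big(\nabla(f^e_R)\big)-\mu(f^e_R)+\nu(f^e_R)\big|\leq Ca^2R^{d-2}.
\]
With (\ref{good1}) and (\ref{good2}), this yields
\begin{equation}\label{step}
|\bar z(R)-\bar z(2R)|\leq Ca\,(a/R)^{1/4}.
\end{equation}

For large $R$ there is a direct bound. Group the copies of $\Omega$ into the cells $\zeta+[-1,1]^d$, $\zeta\in2\Z^d$. The part of $J$ coming from one cell has total variation at most $2^da$. Its total mass is zero, because the $2^d$ reflections of a vector sum to zero. Hence $|\bar z(R)|\leq Ca/R$ for $R\geq1$.

Let $M$ be a power of two and $R_0=2M\sqrt d$. Suppose that $(x_0,R)$ is good for every $R\in\{a,2a,4a,\ldots\}$ with $R\leq R_0$. Starting from $R=Ma$, apply (\ref{step}) and double $R$ until $R\geq M$, and then use the direct bound. This gives
\begin{equation}\label{drift}
|\bar z(Ma)|\leq C_1aM^{-1/4},
\end{equation}
where $C_1$ depends only on $d$ and $\chi$. Fix $M$ with $C_1M^{-1/4}<1/4$. Then fix $\mathcal F$, $\mathcal V$ and $\varepsilon$ as in Lemma \ref{l:rigid}, enlarged by the $f^e$ and $v^e$.

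Let $\ell_n\leq a\leq\sqrt d$, and let $n$ be so large that $\log n\geq1/\varepsilon$. Every red point is within $\sqrt d\,a$ of some $x_0\in a\Z^d\cap\Omega$. If $a/2<r\leq a$, then Lemma \ref{l:rigid} and (\ref{drift}) show that either $\mathcal D_a$ fails, or some pair $(x_0,R)$ is not good, where $x_0\in a\Z^d\cap\Omega$ and $R$ is one of the dyadic scales above. There are at most $Cn$ such pairs. We bound the three kinds of failure in turn.

First, Chernoff's bound gives $\P(\mathcal D_a^c)\leq Cn\exp(-na^d/3)$.

Second, $\mu(f_R)$ and $\nu(f_R)$ are averages of $n$ independent variables with mean $R^d\int f$, absolute value at most $C$ and variance at most $CR^d$. By Bernstein's inequality, (\ref{good1}) fails for a given pair with probability at most
\[
C\exp\{-cnR^d(a/R)^{5/2}\}\leq C\exp(-cna^d).
\]

Third, apply Lemma \ref{l:flow} with $b=\varepsilon a(a/R)^{1/4}$. The probability that $\mathcal D_a$ holds, $r\leq a$, and (\ref{good2}) fails for a given pair is at most
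\[
C\exp(-cna^3R^{d-3})\leq C\exp(-cna^d).
\]
The last two displays use $d\geq3$ and $R\geq a$.

Therefore $\P(a/2<r\leq a)\leq Cn\exp(-cna^d)$. Sum this over the $O(\log n)$ values $a=2^{-j}\sqrt d$ that exceed $t$. The finitely many remaining $n$ are covered by enlarging $C$, since $r\leq\sqrt d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:approx}]
Write $K=K_n$. If $d=2$, then $g_K\leq C\log n$. The Poincar\'e inequality gives $\var(F)\leq\pi^{-2}\E|\nabla F|^2\leq C\E F$, so $\E F^2\leq C(\log n)^2$. Since $\sum_B\mathcal E(B)^2\leq F^2$, the right side of (\ref{ineq}) is at most
\[
CK^{-2}\log n+CK^2(\log n)^2/n\leq Cn^{-1/2}(\log n)^{3/2}.
\]

If $d\geq3$, then $g_K\leq CK^{d-2}$, so the first term of (\ref{ineq}) is at most $C\ell_n^2\E F$. By Theorem \ref{t:edge} and Chernoff's bound, outside an event of probability at most $Cn^{-3}$ we have $r\leq C\ell_n$, and every $B\in\mathcal B_K$ contains at most $C\log n$ red points. Each $B$ then meets at most $C\log n$ edges, so $\mathcal E(B)\leq C\ell_n^2\log n$ and
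\[
\frac{K^d}{n}\sum_B\mathcal E(B)^2\leq\frac{K^d}{n}\,F\max_B\mathcal E(B)\leq C\ell_n^2F .
\]
On the exceptional event the left side is at most $CF^2\leq Cn^2$. So the right side of (\ref{ineq}) is at most $C\ell_n^2\E F+C/n$, and Assumption \ref{a:mean} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Write $Q_K=\sum_{\alpha<\beta}W_{\alpha\beta}$, where $W_{\alpha\beta}=2n^{-1}s_\alpha s_\beta H_K(Z_\alpha,Z_\beta)$. Each term has mean zero given either of its arguments. Hence the terms are orthogonal, $\E Q_K=0$, and
\begin{equation}\label{varQ}
\var(Q_K-Q_{K'})=(8-4/n)\sum_{K'<|k|\leq K}\lambda_k^{-2}
\end{equation}
for $0\leq K'\leq K$, with $Q_0=0$.

(i) For $d\leq3$ the series $\sum_k\lambda_k^{-2}$ converges. Theorem \ref{t:approx} and (\ref{varQ}) give the limit of the variance, and also
\begin{equation}\label{trunc}
\lim_{K\to\infty}\limsup_{n\to\infty}\E(F-\E F-\kappa Q_K)^2=0 .
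\end{equation}
For fixed $K$, the $S_k$ with $0<|k|\leq K$ converge jointly in distribution to the $\sqrt2\,\xi_k$, and $n^{-1}\sum_\alpha\phi_k(Z_\alpha)^2\to2$ in probability. So $Q_K\overset{d}{\to}2\sum_{0<|k|\leq K}(\xi_k^2-1)/\lambda_k$. This series converges in $L^2$ as $K\to\infty$, and (\ref{trunc}) completes the proof.

(ii) Let $K=K_n$. In dimension four,
\[
\sum_{0<|k|\leq K}|k|^{-4}=\frac{\pi^2}{8}\log K+O(1),
\]
where the sum is over $\mathbb N_0^4$. Since $\log K\sim\frac14\log n$, (\ref{varQ}) gives $\sigma_n^2=\var(Q_K)\sim(4\pi^2)^{-1}\log n$. By Theorem \ref{t:approx}, $\var(F-\kappa Q_K)=o(\sigma_n^2)$. It remains to show that $Q_K/\sigma_n\overset{d}{\to}N(0,1)$.

By de Jong (1987, Proposition 3.2), this holds if the sums of
\[
\E W_{\alpha\beta}^4,\qquad\E W_{\alpha\beta}^2W_{\alpha\beta'}^2,\qquad\E W_{\alpha\beta}W_{\alpha\beta'}W_{\alpha'\beta}W_{\alpha'\beta'}
\]
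over distinct indices are all $o(\sigma_n^4)$. We have $|H_K|\leq CK^2$ and $\sup_x\int H_K(x,y)^2dy\leq C\log n$. So the three sums are bounded in absolute value by
\[
Cn^{-2}K^4\log n,\qquad Cn^{-1}(\log n)^2,\qquad C\sum_{k\neq0}\lambda_k^{-4}.
\]
All three are $O(1)$, while $\sigma_n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:tour}]
The limits follow from Lemma \ref{l:examples} and Theorem \ref{t:main} with $\kappa=2$. Theorem \ref{t:approx}, applied to both $T_n$ and $M_n$, gives $\var(T_n-2M_n)=o(\var(T_n))$. This implies the claim about the correlation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
The likelihood ratio with respect to Assumption \ref{a:iid} has second moment $(1+n^{-1}\int h^2)^n\leq\exp\int h^2$. By the Cauchy--Schwarz inequality and (\ref{trunc}), the mean of $|F-\E_0F-\kappa Q_K|$ under the new law tends to zero as $n\to\infty$ and then $K\to\infty$. For fixed $K$, the $S_k$ now converge jointly in distribution to the $\sqrt2\,\xi_k-h_k$, and still $n^{-1}\sum_\alpha\phi_k(Z_\alpha)^2\to2$ in probability. The resulting series converges in $L^2$ as $K\to\infty$, which proves the claim.
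\end{proof}

\section*{References}
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Alberti, G. and L. Ambrosio (1999). A geometrical approach to monotone functions in $\R^n$. \emph{Mathematische Zeitschrift} 230, 259--316.
\item Ambrosio, L., F. Stra and D. Trevisan (2019). A PDE approach to a 2-dimensional matching problem. \emph{Probability Theory and Related Fields} 173, 433--477.
\item Barthe, F. and C. Bordenave (2013). Combinatorial optimization over two random point sets. In \emph{S\'eminaire de Probabilit\'es XLV}, 483--535. Springer.
\item Beardwood, J., J. H. Halton and J. M. Hammersley (1959). The shortest path through many points. \emph{Proceedings of the Cambridge Philosophical Society} 55, 299--327.
\item Caffarelli, L. and Y. Y. Li (2003). An extension to a theorem of J\"orgens, Calabi, and Pogorelov. \emph{Communications on Pure and Applied Mathematics} 56, 549--583.
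\item Capelli, R., S. Caracciolo, A. Di Gioacchino and E. M. Malatesta (2018). Exact value for the average optimal cost of the bipartite traveling salesman and two-factor problems in two dimensions. \emph{Physical Review E} 98, 030101.
\item Caracciolo, S., A. Di Gioacchino, M. Gherardi and E. M. Malatesta (2018). Solution for a bipartite Euclidean traveling-salesman problem in one dimension. \emph{Physical Review E} 97, 052109.
\item Caracciolo, S., C. Lucibello, G. Parisi and G. Sicuro (2014). Scaling hypothesis for the Euclidean bipartite matching problem. \emph{Physical Review E} 90, 012118.
\item de Jong, P. (1987). A central limit theorem for generalized quadratic forms. \emph{Probability Theory and Related Fields} 75, 261--277.
\item Feng, S. (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher. arXiv:2610.14304.
\item Feng, S. and G. Mordant (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597.
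\item Figalli, A. (2017). \emph{The Monge--Amp\`ere Equation and Its Applications}. European Mathematical Society.
\item Goldman, M. and M. Huesmann (2022). A fluctuation result for the displacement in the optimal matching problem. \emph{Annals of Probability} 50, 1446--1477.
\item Goldman, M., M. Huesmann and F. Otto (2021). Quantitative linearization results for the Monge--Amp\`ere equation. \emph{Communications on Pure and Applied Mathematics} 74, 2483--2560.
\item Goldman, M., L. Koch and D. Trevisan (2026). Large-scale regularity theory for optimal $p$-transport maps and application to concentration in the matching problem. arXiv:2611.25660.
\item Goldman, M. and D. Trevisan (2021). Convergence of asymptotic costs for random Euclidean matching problems. \emph{Probability and Mathematical Physics} 2, 341--362.
\item Goldman, M. and D. Trevisan (2024). Optimal transport methods for combinatorial optimization over two random point sets. \emph{Probability Theory and Related Fields} 188, 1315--1384.
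\item Hong, Y. and H. White (1995). Consistent specification testing via nonparametric series regression. \emph{Econometrica} 63, 1133--1159.
\item Itai, A., C. H. Papadimitriou and J. L. Szwarcfiter (1982). Hamilton paths in grid graphs. \emph{SIAM Journal on Computing} 11, 676--686.
\item Ledoux, M. (2019). A fluctuation result in dual Sobolev norm for the optimal matching problem. Manuscript, Universit\'e de Toulouse.
\item Maurey, B. (1991). Some deviation inequalities. \emph{Geometric and Functional Analysis} 1, 188--197.
\item Schulz, U., J. Villain, E. Br\'ezin and H. Orland (1988). Thermal fluctuations in some random field models. \emph{Journal of Statistical Physics} 51, 1--27.
\item Steele, J. M. (1997). \emph{Probability Theory and Combinatorial Optimization}. SIAM.
\item Yukich, J. E. (1998). \emph{Probability Theory of Classical Euclidean Optimization Problems}. Springer.
\end{list}

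\end{document}
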